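\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathsf{R}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\lev}{\operatorname{lev}}

\title{Maximal Matching, List Coloring, and Bootstrapping in Almost Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A maximal matching and a $(\Delta+1)$-coloring can be found greedily, provided that one remembers every choice made so far. For general $n$-vertex graphs, the best deterministic space bound we know of for either problem is $O(\log^2 n)$, which dates from the parallel algorithms of the 1980s.

We prove that a maximal matching can be computed deterministically in space $2^{O(\sqrt{\log\log n})}\log n$, and that $(\deg+1)$-list coloring can be solved deterministically in space $O(\log n\,(\log\log n)^3)$. In particular, both problems are solvable in space $O(\log^{1+\alpha}n)$ for every $\alpha>0$.

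The proofs follow a bootstrapping plan that Hoza and Umans devised for derandomization: amplify a subroutine, convert the result into a form whose recursive calls share most of their memory, and repeat. In their setting the conversion is a hypothesis. In ours it can be carried out unconditionally.
\end{abstract}

\section{Introduction}

\subsection{Greedy problems vs.\ small space}

Maximal matching, $(\Delta+1)$-vertex coloring, $(2\Delta-1)$-edge coloring and maximal independent set are the four standard \emph{symmetry-breaking} problems. Each has a trivial sequential algorithm, and each has an efficient parallel algorithm \cite{KW85,Lub86,ABI86,II86}. Luby's algorithm \cite{Lub86} solves all four in $O(\log n)$ rounds. Each of its rounds can be derandomized in logspace, so composing them takes space $O(\log^2 n)$.

Is the second logarithm necessary? For \emph{maximum} matching, removing it would improve Savitch's theorem, because that problem is $\mathbf{NL}$-hard \cite{CSV84}. No such obstacle is known for the symmetry-breaking problems. Yet we know of no earlier $o(\log^2 n)$ bound for any of them on general graphs. We obtain space $\log^{1+o(1)}n$ for the first three. Two other lines of work deserve comparison.

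\begin{itemize}
\item Undirected connectivity is in $\mathbf{L}$ \cite{Rei08}, and a proof that $\mathbf{L}=\mathbf{BPL}$ was recently announced \cite{Ope26}. The latter does not directly apply here. A small-space machine cannot store a partial matching, so it must recompute earlier rounds using the \emph{same} coins, whereas a $\mathbf{BPL}$ machine sees each coin once. We use neither result.
\item The closest algorithmic work is on local and massively parallel computation. Ghaffari and Uitto \cite{GU19} and Ghaffari \cite{Gha22} simulate many symmetry-breaking rounds on nested sparse subgraphs. Chang et al.\ \cite{CFGUZ19} and Czumaj, Davies and Parter \cite{CDP20} color a graph by recursively splitting its vertices and colors into bins. These models allow memory polynomial in the degree or in $n$. We must fit the entire recursion stack and all the random bits into $\log^{1+o(1)}n$ bits.
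\end{itemize}

We do not prove that these problems are in $\mathbf{L}$, our algorithms are not shown to run in polynomial time, and we give no improvement for maximal independent set.

\subsection{Two types of recursive call}

Our starting point is the paper of Hoza and Umans \cite{HU16}. They view the algorithm of Saks and Zhou \cite{SZ99}, as extended by Armoni \cite{Arm98}, as a transformation that makes a simulator more powerful by calling it recursively. If each pending call keeps its whole workspace, nothing is gained by iterating the transformation. But if the simulator has a special form, in which the large part of the workspace is \emph{shared} among pending calls, then each call is cheap. Hoza and Umans assume that the output of the transformation can be converted back to the special form. Alternating amplification with conversion then drives the space exponent down to $1+\alpha$.

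The same distinction arises for graph problems. An ordinary call remembers a vertex, at a price of $\log n$ bits. On a graph of degree $2^k$, all calls can instead share one \emph{pebble}, and each needs only $O(k)$ bits to remember how to move the pebble back. This is the rotation-map bookkeeping of \cite{RVW02,Rei08}; see also \cite{Tri08,Yan26}. Our special form is therefore a procedure for \emph{low-degree} graphs. Amplification is sequential repetition. The conversion must turn a procedure for low-degree graphs into one for all graphs.

\subsection{Proof techniques}

The obvious conversion is to pass to a random sparse subgraph. The difficulty is that one sample has to serve for many rounds, since fresh samples would cost too many random bits. Those rounds depend on the sample, and they might make progress on it without making progress on the graph. We need conversions that work however the inner procedure behaves.

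For matching, we split each vertex into many \emph{units} and spread its edges over the units using an expander, in the spirit of the replacement product \cite{RVW02}. This gives a low-degree graph. \emph{Every} nearly maximal matching of that graph projects to a nearly maximal \emph{fractional} matching of the original graph, with small weights. It remains to round the fractional matching almost losslessly. We build the rounding procedure by a second bootstrapping argument, a recursive form of the R\"odl nibble \cite{Rod85,PS89}. It uses random vertex partitions, as in \cite{CLMMOS18}, and a deterministic analog of equalizing coin flips \cite{MR02}. As in the construction of targeted generators in \cite{HU16}, the seed of the inner procedure is short enough that we can learn its probabilities by trying all seeds.

For coloring, we use bins as in \cite{CFGUZ19,CDP20}. Binning requires neighbors to have lists of either comparable or very different sizes. We arrange this by letting some vertices sit out each round, according to a rotating schedule in the style of the shifting technique \cite{HM85}.

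\section{Formal statement of main results}

Our machines have a read-only input of length $N$ and a write-only output; only the work tape counts as space. Graphs are simple and undirected, and logarithms are base two. We assume that $N$ is large, and we write $\lambda=\lceil\log\log N\rceil$.

\begin{thm}\label{thm:matching}
There is a deterministic algorithm that outputs a maximal matching of a given graph using space $2^{O(\sqrt{\log\log N})}\log N$.
\end{thm}

\begin{thm}\label{thm:coloring}
There is a deterministic algorithm that, given a graph and lists $L(v)$ with $|L(v)|>\deg(v)$, outputs a proper coloring in which each $v$ gets a color from $L(v)$, using space $O(\log N\,(\log\log N)^3)$.
\end{thm}

Theorem~\ref{thm:matching} gives a $2$-approximate vertex cover in the same space. Theorem~\ref{thm:coloring} includes $(\Delta+1)$-vertex coloring. Applied to the line graph, it also gives $(2\Delta-1)$-edge coloring.

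\section{The pebble model}

A graph is \emph{$k$-bounded} if its degrees are at most $2^k$ and its edge weights, if any, are fractions with numerator and denominator at most $2^k$. The edges at a vertex $v$ are numbered $1,\dots,d(v)$; these numbers are \emph{ports}. All vertex names will have length $O(\lambda\log N)$.

Memory is divided into a \emph{seed}, a \emph{pebble} holding one vertex name, a \emph{scratch area}, and a \emph{stack}. The first three are shared by all calls. Nothing in the scratch area is needed after a subroutine call, and $O(\lambda\log N)$ bits of it will always suffice.

\begin{defn}
A \emph{navigator} for a graph is a routine that, given a port, moves the pebble across the corresponding edge. It returns the port of that edge at its other end, and the weight if there is one. If the port does not exist, it says so. A \emph{test} for a set of vertices or edges decides whether the vertex under the pebble, or the edge at a given port, is in the set. It leaves the pebble where it found it.
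\end{defn}

\begin{defn}
A \emph{procedure} maps a graph and a uniformly random seed to one or two sets of vertices or edges. It has \emph{cost} $S$ if the seed has at most $S$ bits and, given a navigator that uses $U$ bits of stack, its outputs have tests that use at most $U+S$ bits of stack.
\end{defn}

A \emph{local rule} decides membership in a set using a constant number of nested loops over ports, $O(k+\lambda)$ bits of variables, given tests, comparisons of names, and computations on the pebble and seed in the scratch area.

\begin{lem}\label{lem:book}
Consider a $k$-bounded graph whose navigator and given tests use at most $U$ bits of stack.
\begin{enumerate}
\item A set defined by a local rule has a test that uses $U+O(k+\lambda)$ bits of stack.
\item A subgraph defined by local rules has a navigator that uses $U+O(k+\lambda)$ bits of stack.
\item Suppose procedures of costs $S_1,\dots,S_J$ are run with independent seeds on a sequence of subgraphs, each defined by local rules from the previous subgraph and output. The union of the outputs is a procedure of cost $\sum_j(S_j+O(k+\lambda))$.
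\end{enumerate}
\end{lem}

\begin{proof}
A local rule holds a constant number of ports, including those needed to retrace its moves. It compares two names one bit at a time, walking to each vertex in turn and storing only an $O(\lambda)$-bit position. A pending call also holds $O(1)$ indices and pointers into the stack and seed, which identify its arguments. These take $O(\lambda)$ bits, since the total space is $\log^{O(1)}N$. Calls are made one at a time, so this proves (1).

For (2), number the retained edges at each vertex in the inherited order, and translate ports by counting. For (3), induction shows that the navigator for subgraph $j$ uses $U+\sum_{i<j}(S_i+O(k+\lambda))$ bits. To test the union, go through the subgraphs in order, translating ports and testing each output.
\end{proof}

We use the following standard constructions.

\begin{lem}[\cite{NN93,AGHP92}]\label{lem:bias}
\leavevmode
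\begin{enumerate}
\item For every $r$ and $\theta\in(0,1)$ there is a $\theta$-biased multiset in $\{0,1\}^r$ of size at most $(2r/\theta)^2$, enumerable in space $O(r+\log(1/\theta))$.
\item For $b\ge\lambda$, a seed of $O(b)$ bits can assign a $b$-bit string to every name of length $O(\lambda\log N)$, so that the strings of any six distinct names are within total variation distance $2^{-b}$ of independent uniform strings. Each string is computable from its name and the seed in space $O(\lambda\log N+b)$.
\end{enumerate}
\end{lem}

\paragraph{Coin flips.} Whenever we flip coins for vertices, edges or colors, we use Lemma~\ref{lem:bias}(2) with a fresh seed. The string of an edge is the XOR of the strings of its two (endpoint, port) pairs. In a step on a $k$-bounded graph with parameter $s$, we take $b$ to be a large constant multiple of $k+s+\lambda$.

Every estimate below comes from the expectation of a sum of $2^{O(k+s)}$ terms. Each term has magnitude $2^{O(k+s)}$ and depends on at most six strings. Replacing independent coins of exactly the stated biases by Lemma~\ref{lem:bias} therefore changes the estimate by at most $2^{-C(k+s)}$, for any constant $C$ we choose. We calculate with independent coins and leave room for this error.

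\section{The rounding transformation}

An edge \emph{survives} a matching if neither endpoint is matched.

\begin{defn}
A \emph{$\beta$-reducer} is a procedure that outputs a matching such that the expected number of surviving edges is at most $\beta|E|$. A \emph{rounder} with \emph{loss} $\theta$ and \emph{threshold} $\tau$ takes a graph with weights $x_e\in[0,\tau]$ satisfying $\sum_{e\ni v}x_e\le1$ for every $v$. It outputs a matching that contains each edge $e$ with probability at least $(1-\theta)x_e$.
\end{defn}

Weak versions of both come from a single parallel round, as in \cite{II86,Lub86}.

\begin{lem}\label{lem:base}
On $k$-bounded graphs there are a rounder with loss $15/16$ and threshold $1$, and a $(31/32)$-reducer, each of cost $O(k+\lambda)$.
\end{lem}

\begin{proof}
Mark each edge $e$ with probability $x_e/4$, and select the marked edges that touch no other marked edge. The edges touching $e$ have total marking probability at most $1/2$. So $e$ is selected with probability at least $x_e/8$, or $x_e/16$ after allowing for the coins.

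For the reducer, round the weights $x_{uv}=1/\max\{d(u),d(v)\}$. Selecting $uv$ destroys at least $1/x_{uv}$ edges, and each edge is destroyed by at most two selected edges. The expected number destroyed is at least $|E|/32$.
\end{proof}

\begin{thm}\label{thm:round}
Let $s\ge\max\{\lambda,20\}$ be an integer. Let $\theta=15/16$, or let $\theta=2^{-s'}$ for an integer $1\le s'\le s/2$. Suppose $\R$ is a rounder with loss $\theta$ and threshold at least $2^{-20s}$, of cost $S$ on $40s$-bounded graphs. Put $J=\lceil 2s/\log(1/\theta)\rceil$. Then there is a rounder with loss $2^{-s}$ and threshold $2^{-40s}$, of cost $O(k+J(S+s))$ on $k$-bounded graphs.
\end{thm}

Throughout this section, $\gamma=2^{-2s}$. Note that $\theta\ge\gamma$ and $J\le22s$.

\subsection{One nibble}

\begin{lem}\label{lem:nibble}
Let $m$ be an integer with $\gamma^{-19}\le m\le\gamma^{-20}$. There is a procedure of cost $O(S+s)$ that takes a graph $H$ of degree at most $m$ and outputs a matching $M$ and an induced subgraph $H'$ with the following properties. No vertex of $H'$ is matched by $M$. The degree of $H'$ is at most $m'=\lceil(1+\gamma)\theta m\rceil$. Every edge $e$ of $H$ satisfies
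\[
\Pr[e\in M]\ge(1-4\gamma)\frac{1-\theta}{m},\qquad \Pr[e\in H']\ge(1-\gamma)\theta^2.
\]
\end{lem}

\begin{proof}
\emph{Groups.} Put each vertex $v$ in a random group $g(v)\in\{1,\dots,Q\}$, where $Q=\gamma^{-8}$. Let $\bar m=\lceil(1+\gamma)m/Q\rceil$. Define $\bar H$ on the same vertices by keeping an edge if it lies inside a group and each endpoint has at most $\bar m$ neighbors in that group.

Condition on an edge lying inside a group. The number of other neighbors of an endpoint in that group has mean and variance at most $m/Q$. By Chebyshev's inequality it reaches $\bar m$ with probability at most $Q/(\gamma^2m)\le\gamma^9$. Hence $\Pr[e\in\bar H]\ge(1-\gamma)/Q$.

\emph{Calibration.} Fix the groups, and give each edge of $\bar H$ weight $1/\bar m\le2^{-20s}$. Pad the seed of $\R$ to a length $\rho=O(S+s)$ with $2^\rho\ge16m/\gamma$. Let $T=\lfloor(1-\theta)2^\rho/\bar m\rfloor$. Each edge of $\bar H$ is chosen by $\R$ on at least $T$ seeds.

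For a seed $\sigma$, let $M_\sigma$ consist of the edges $e$ such that $\sigma$ is one of the first $T$ seeds on which $\R$ chooses $e$. This is a matching. A vertex is matched by $M_\sigma$ for at most $\bar mT\le(1-\theta)2^\rho$ seeds $\sigma$. Let $A_\sigma$ consist of the vertices $v$ such that $\sigma$ is one of the first $\theta2^\rho$ seeds for which $M_\sigma$ misses $v$. Thus each edge of $\bar H$ lies in exactly $T$ of the sets $M_\sigma$, and each vertex lies in exactly a $\theta$ fraction of the sets $A_\sigma$.

\emph{Output.} Draw uniform, pairwise independent seeds $\sigma_1,\dots,\sigma_Q$, using $2\rho$ fresh bits. Let $M$ contain the edges of $M_{\sigma_g}$ that lie in group $g$, for all $g$. Let $A=\{v:v\in A_{\sigma_{g(v)}}\}$. Since no edge of $\bar H$ leaves a group, $M$ is a matching and it misses $A$. Let $H'$ be the subgraph of $H$ induced on the vertices of $A$ with at most $m'$ neighbors in $A$.

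\emph{Probabilities.} We have $\bar m\le(1+2\gamma)m/Q$ and $T2^{-\rho}\ge(1-\gamma)(1-\theta)/\bar m$. Therefore
\[
\Pr[e\in M]=\Pr[e\in\bar H]\cdot T2^{-\rho}\ge\frac{(1-\gamma)^2}{1+2\gamma}\cdot\frac{1-\theta}{m}\ge(1-4\gamma)\frac{1-\theta}{m}.
\]
Each vertex is in $A$ with probability exactly $\theta$. Given the groups, these events are independent for two vertices in different groups, and two vertices share a group with probability at most $2/Q$. So for $u\ne v$,
\[
(1-2/Q)\theta^2\le\Pr[u,v\in A]\le\theta^2+2/Q.
\]
The number of neighbors of a given vertex in $A$ thus has mean at most $\theta m$ and variance at most $m+2m^2/Q\le3m^2/Q$. It exceeds $m'$ with probability at most $3/(Q\gamma^2\theta^2)\le3\gamma^2\theta^2$. Consequently $\Pr[e\in H']\ge(1-2/Q-6\gamma^2)\theta^2\ge(1-\gamma)\theta^2$.

\emph{Cost.} The graph $\bar H$ is defined by a local rule. The tests for $M_\sigma$ and $A_\sigma$ use a constant number of nested loops over ports and seeds, with $O(\rho)$-bit counters, around the test for $\R$. So the seed length and the additional stack are both $O(S+s)$.
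\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $m_0=\gamma^{-20}=2^{40s}$. Sample each edge $e$ with probability $(1-\gamma)m_0x_e$, which is at most $1$. Let $H_0$ consist of the sampled edges whose endpoints each have at most $m_0$ sampled edges. Given that $e$ is sampled, the number of other sampled edges at an endpoint has mean and variance at most $(1-\gamma)m_0$. It reaches $m_0$ with probability at most $1/(\gamma^2m_0)$. Hence
\[
\Pr[e\in H_0]\ge(1-2\gamma)m_0x_e.
\]
For $j=0,\dots,J-1$, apply Lemma~\ref{lem:nibble} to $H_j$ with degree bound $m_j$. Call the outputs $M_j$ and $H_{j+1}$, and let $m_{j+1}=\lceil(1+\gamma)\theta m_j\rceil$. The lemma applies because $\theta^j>\gamma$ for $j<J$, and inductively
\[
\gamma^{-19}\le\theta^jm_0\le m_j\le((1+2\gamma)\theta)^jm_0\le\gamma^{-20}.
\]
Output the union of the $M_j$, which are vertex-disjoint. Given $e\in H_0$, the probability that $e$ is output is at least
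\[
\sum_{j<J}\big((1-\gamma)\theta^2\big)^j\frac{(1-4\gamma)(1-\theta)}{((1+2\gamma)\theta)^jm_0}
\ge\frac{(1-4\gamma)(1-3\gamma)^J(1-\theta^J)}{m_0}.
\]
Since $\theta^J\le\gamma$, the overall probability is at least $(1-(3J+7)\gamma)x_e\ge(1-2^{-s})x_e$.

Sampling costs $O(k+s)$. All later graphs are $40s$-bounded, so by Lemma~\ref{lem:book} each nibble adds $O(S+s)$.
\end{proof}

\section{Transforming low-degree reducers into general reducers}

\begin{thm}\label{thm:reduce}
Let $s\ge\max\{\lambda,20\}$ be an integer and let $k\le2^{s-1}$. Suppose $\D$ is a $\beta$-reducer of cost $S$ on $50s$-bounded graphs. Suppose $\R$ is a rounder with loss $2^{-s}$ and threshold $2^{-40s}$, of cost $S'$ on $k$-bounded graphs. Put $J=\lceil9s/\log(1/\beta)\rceil$. Then there is a $2^{-s/2}$-reducer of cost $O(k+S'+J(S+s))$ on $k$-bounded graphs.
\end{thm}

Let $G=(V,E)$ be the input, and put $\theta=2^{-s}$ and $w=5s$. In this section $d(v)$ always means the degree in $G$, and we ignore isolated vertices. Let $\D^J$ run $\D$ a total of $J$ times, each time on the surviving edges. By Lemma~\ref{lem:book}, it is a $2^{-9s}$-reducer of cost $O(J(S+s))$ on $50s$-bounded graphs.

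\subsection{Edges with unequal degrees}

An edge is \emph{skew} if the degrees of its endpoints differ by a factor of at least $2^w=\theta^{-5}$. It then has a \emph{high} end and a \emph{low} end. We remove most skew edges by one round of proposals; compare the degree reduction of \cite{BEPS16}.

\begin{lem}\label{lem:skew}
There is a procedure of cost $O(k+s)$ that outputs a matching which, in expectation, at most $5\theta|E|$ skew edges survive.
\end{lem}

\begin{proof}
Mark each skew edge with probability $\theta^{-2}/d(u)$, where $u$ is its high end. A marked edge is \emph{clean} if no other marked edge has the same low end. Each vertex that is not the low end of any marked edge selects the first clean edge of which it is the high end, if there is one. The selected edges form a matching, defined by a local rule.

Call $u$ \emph{heavy} if it is the high end of at least $\theta d(u)$ skew edges. For heavy $u$, the expected number of marked edges with high end $u$ lies in $[\theta^{-1},\theta^{-2}]$. By Chebyshev's inequality there are none with probability at most $\theta$. Every vertex is the low end of at most $\theta^3$ marked edges in expectation. So $u$ is the low end of a marked edge with probability at most $\theta^3$, and it is the high end of an unclean marked edge with probability at most $\theta^{-2}\theta^3=\theta$. Hence $u$ is matched with probability at least $1-3\theta$.

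At most $\sum_u\theta d(u)=2\theta|E|$ skew edges have a high end that is not heavy. The lemma follows.
\end{proof}

\subsection{Edges with comparable degrees}

For $j\ge0$, define the \emph{window} $V_j=\{v:jw\le\log d(v)<(j+2)w\}$. Every edge that is not skew lies inside some window.

\begin{lem}\label{lem:window}
Let $G_j$ be a subgraph of $G[V_j]$, given by tests. There is a procedure of cost $O(k+S'+J(S+s))$ that outputs a matching of $G_j$ which, in expectation, at most $4\theta\sum_{v\in V_j}d(v)$ edges of $G_j$ survive.
\end{lem}

\begin{proof}
If $j\le8$, then $G_j$ is $50s$-bounded and we run $\D^J$. So let $j\ge9$ and $m=2^{jw}$. We may assume that $V_j$ is nonempty, so $jw\le k$.

\emph{The auxiliary graph.} Let $Y\subseteq\{0,1\}^{jw}$ be the $\theta$-biased multiset of Lemma~\ref{lem:bias}. Since $2k\le2^s$, we have $|Y|\le2^{4s}$. Identify residues modulo $m$ with $jw$-bit strings. For a port $a$, let
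\[
\Gamma(a)=\{(a\bmod m)\oplus y:y\in Y\}.
\]
The vertices of $G^*$ are the \emph{units} $(u,i)$ with $u\in V_j$ and $i\in\{0,1\}^{jw}$. For each edge $uv$ of $G_j$, whose ports in $G$ are $a$ at $u$ and $a'$ at $v$, join $(u,i)$ to $(v,i')$ for all $i\in\Gamma(a)$ and $i'\in\Gamma(a')$. We say that these edges \emph{lie over} $uv$.

A vertex of $V_j$ has at most $2^{2w}$ ports in each residue class. So $G^*$ has degree at most $2^{2w}|Y|^2\le2^{18s}$, and it has at most $2^{8s}|E(G_j)|$ edges. Run $\D^J$ on $G^*$ to get a matching $M^*$. In expectation, at most $\theta|E(G_j)|$ edges of $G^*$ survive.

\emph{Rounding.} For an edge $e$ of $G_j$, let $x_e$ be the number of edges of $M^*$ lying over $e$, divided by $m$. Then $\sum_{e\ni u}x_e$ is the fraction of the units of $u$ that are matched, and $x_e\le|Y|/m\le2^{-40s}$. Run $\R$ on these weights and output the result.

\emph{Correctness.} Fix $M^*$. Call $u$ \emph{full} if at least a $1-\theta$ fraction of its units are matched. A full vertex is matched by $\R$ with probability at least $(1-\theta)^2\ge1-2\theta$.

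Suppose $u$ is not full. Let $F$ be the set of indices of its unmatched units, so $|F|>\theta m$. Call a port $a$ at $u$ \emph{bad} if $\Gamma(a)\cap F=\emptyset$. Let $Z$ be the set of residues $z$ with $(z\oplus Y)\cap F=\emptyset$. The Cayley graph generated by $Y$ has nontrivial normalized eigenvalues of magnitude at most $\theta$, and it has no edge between $Z$ and $F$. The expander mixing lemma gives $|Z||F|/m\le\theta\sqrt{|Z||F|}$, so $|Z|\le\theta m$. As $d(u)\ge m$, the number of bad ports at $u$ is at most $\theta m\lceil d(u)/m\rceil\le2\theta d(u)$. This holds for every possible $M^*$.

If an edge of $G_j$ has no full endpoint and no bad port, then some surviving edge of $G^*$ lies over it. So the expected number of surviving edges of $G_j$ is at most
\[
2\theta|E(G_j)|+2\theta\sum_{v\in V_j}d(v)+\theta|E(G_j)|\le4\theta\sum_{v\in V_j}d(v).
\]

\emph{Cost.} The pebble for $G^*$ is the pebble for $G$ together with a $jw$-bit register for $i$. The routine that computes $x_e$ allocates this register on the stack, and the navigator for $G$ never touches it. To navigate $G^*$, order the neighbors of $(u,i)$ by the pair $(a,i')$. A port and its return port are found by looping over such pairs and counting, which adds $O(k+s)$ bits of stack. To compute $x_e$, loop over the edges lying over $e$ and test each for membership in $M^*$. The weighted graph thus has a navigator using $O(k+J(S+s))$ additional bits, and $\R$ adds $S'$.
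\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
There are three stages. First apply Lemma~\ref{lem:skew}. Next apply Lemma~\ref{lem:window} for all even $j$, and then for all odd $j$. In each case $G_j$ is induced on the vertices of $V_j$ that are unmatched when the stage begins.

Windows of the same parity are disjoint, so the outputs form a matching. Within a stage, all windows use the same seed, and the test for an edge computes its window and runs only that window's test. The three stages together therefore have the claimed cost.

Each vertex lies in at most two windows. By linearity of expectation, at most $5\theta|E|+4\theta\cdot4|E|=21\theta|E|\le2^{-s/2}|E|$ edges survive on average.
\end{proof}

\section{Proof of Theorem~\ref{thm:matching}}

\subsection{Iterating the transformations}

Let $K=2^{\lceil\sqrt\lambda\rceil}$ and $s_i=2\lambda K^i$. Let $t$ be the largest index with $s_t\le\log N$, so $t\le\sqrt\lambda$. Every graph below is $k$-bounded with $k\le50\log N$, so the condition $k\le2^{s_i-1}$ always holds.

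\begin{lem}\label{lem:iterate}
For each $i\le t$ there are a rounder $\R_i$ with loss $2^{-s_i}$ and threshold $2^{-40s_i}$, and a $2^{-s_i/2}$-reducer $\D_i$. On $k$-bounded graphs with $k\le50\log N$, both have cost at most $ck+C_is_i$, where $c$ is an absolute constant and $C_i\le2^{O(\sqrt\lambda)}$.
\end{lem}

\begin{proof}
Obtain $\R_i$ from $\R_{i-1}$ by Theorem~\ref{thm:round}, and obtain $\D_i$ from $\D_{i-1}$ and $\R_i$ by Theorem~\ref{thm:reduce}, both with $s=s_i$. For $i=0$, use Lemma~\ref{lem:base} in place of $\R_{i-1}$ and $\D_{i-1}$.

The procedures of index $i-1$ are only called on $50s_i$-bounded graphs. The coefficient of $k$ therefore does not depend on $i$. For $i=0$ we have $J=O(s_0)$ and $S=O(s_0)$, so $C_0=O(\lambda)$. For $i\ge1$ we have $J=O(K)$ and $S\le50cs_i+C_{i-1}s_{i-1}$. Hence $C_i=O(K+C_{i-1})$ with an absolute constant. It follows that $C_i\le2^{O(t)}(K+\lambda)=2^{O(\sqrt\lambda)}$.
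\end{proof}

\subsection{Removing the randomness}

Run $\D_t$ on the surviving edges $\lceil4\log N/s_t\rceil$ times in succession. The expected number of edges that survive is at most $N\cdot N^{-2}<1$, so some seed produces a maximal matching. Since $\log N/s_t<K$, Lemmas~\ref{lem:book} and~\ref{lem:iterate} bound the total cost by
\[
O(\log N/s_t)\cdot O(\log N+C_ts_t)=O((K+C_t)\log N)=2^{O(\sqrt\lambda)}\log N.
\]
The input graph has a navigator using $O(\log N)$ bits. Each of the at most $t+1$ nested auxiliary graphs lengthens names by $O(\log N)$ bits, so names have the promised length. The deterministic algorithm tries all seeds, checks maximality using the test, and prints the first maximal matching it finds. \qed

\section{Proof of Theorem~\ref{thm:coloring}}

Rename each color by the position of its first occurrence in the input. Following Luby \cite{Lub86}, form a graph whose \emph{nodes} are the pairs $(v,c)$ with $c\in L(v)$. Two distinct nodes are adjacent if they have the same vertex, or if they have the same color and adjacent vertices. Independent sets of nodes are exactly the proper partial colorings. Our pebble will hold a node.

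An \emph{instance} $X$ is an induced subgraph of this graph. Let $\ell_X(v)$ be the number of nodes of $v$ in $X$; their colors form the list of $v$ in $X$. Let $N_X(v)$ be the set of neighbors of $v$ whose lists in $X$ meet that of $v$. The \emph{surplus} of $v$ is
\[
\sigma_X(v)=\ell_X(v)-|N_X(v)|.
\]
The \emph{residual instance} of a partial coloring is obtained by deleting the chosen nodes and all adjacent nodes. If $v$ stays uncolored, its surplus does not decrease. Indeed, each color it loses is taken by a different member of $N_X(v)$, whose list becomes empty.

Let $W=\lambda$. For an integer $s\ge3$, write $g=20s$.

\begin{defn}
A vertex is \emph{$s$-secure} in $X$ if $\sigma_X(v)\ge2^{-g}\ell_X(v)>0$. An \emph{$s$-colorer} is a procedure on $Wg$-bounded instances that outputs a partial coloring, and leaves each $s$-secure vertex uncolored with probability at most $2^{-s-1}$.
\end{defn}

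\begin{lem}\label{lem:trial}
There is a $3$-colorer of cost $O(W)$.
\end{lem}

\begin{proof}
Mark each node of $v$ with probability $p_v=1/(4\ell_X(v))$, and choose the marked nodes with no marked neighbor. A vertex of positive surplus is colored with probability at least
\[
\ell_X(v)p_v-\ell_X(v)^2p_v^2-p_v\sum_{u\in N_X(v)}\ell_X(u)p_u\ge\frac14-\frac1{16}-\frac1{16}=\frac18,
\]
or $1/9$ after allowing for the coins. Repeat $24$ times on the residual instances, and note that $(8/9)^{24}<2^{-4}$.
\end{proof}

\subsection{Transforming instances into low-degree instances}

For a vertex with a nonempty list, let $\lev(v)=\lfloor(\log\ell_X(v))/g\rfloor$. Given an integer $r$, say that $v$ \emph{rests} if $\lev(v)\equiv r\pmod W$.

\begin{lem}\label{lem:sparsify}
Given a $k$-bounded instance $X$ and an integer $r$, a procedure of cost $O(k+s+\lambda)$ outputs a $Wg$-bounded instance $X'\subseteq X$. Each vertex that has positive surplus in $X$ and does not rest is $s$-secure in $X'$ with probability at least $1-2^{-s-1}$.
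\end{lem}

\begin{proof}
Discard the nodes of resting vertices. For any other $v$, let $a(v)$ be the largest integer below $\lev(v)$ that is congruent to $r$ modulo $W$. Define the \emph{depth} $\kappa(v)=\max\{0,(a(v)+\frac12)g\}$, and let $\mu(v)=2^{-\kappa(v)}\ell_X(v)$. Since $a(v)<\lev(v)<a(v)+W$, we have:
\begin{enumerate}
\item[(i)] $4\mu(v)\le2^{Wg}$, and $\mu(v)\ge2^{g/2}$ unless $\kappa(v)=0$.
\item[(ii)] If $\kappa(u)>\kappa(v)$, then $\kappa(u)\ge(\lev(v)+\frac32)g$. Hence $2^{-\kappa(u)}$ is at most $2^{-g/2}/\ell_X(v)$ and at most $2^{-3g/2}$.
\end{enumerate}

\emph{Construction.} Let $\theta=2^{-s-2}$. Give each vertex $v$ a random string $z_v$, give each color $c$ a random string $h_c$, and \emph{defer} each vertex with probability $\theta$. A node $(v,c)$ is \emph{sampled} if $v$ is not deferred and $h_c$ agrees with $z_v$ in the first $\kappa(v)$ bits. A sampled node $(v,c)$ is \emph{kept} unless it is adjacent to a sampled node $(u,c)$ with $\kappa(u)>\kappa(v)$. Let $X'$ consist of the kept nodes with at most $2^{Wg}$ kept neighbors. This is a local rule.

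\emph{Analysis.} Fix $v$ as in the statement, and write $\ell,\kappa,\mu$ for $\ell_X(v),\kappa(v),\mu(v)$. Define three counts, ignoring resting vertices.
\begin{itemize}
\item $Y$ counts the colors $c$ in the list of $v$ such that $h_c$ and $z_v$ agree in the first $\kappa$ bits.
\item $Z$ counts the $u\in N_X(v)$ of depth $\kappa$ that are not deferred and such that $z_u$ and $z_v$ agree in the first $\kappa$ bits.
\item $B$ counts the pairs $(c,u)$ such that $c$ is counted by $Y$, $u\in N_X(v)$ has depth greater than $\kappa$, and $h_c$ and $z_u$ agree in the first $\kappa(u)$ bits.
\end{itemize}
If $v$ is not deferred, it keeps between $Y-B$ and $Y$ nodes. Adjacent kept nodes have equal depth, so at most $Z$ neighbors share a kept color with $v$.

We have $\mathbb E Y=\mu$ and $\mathbb E Z\le(1-\theta)\mu$, because $|N_X(v)|<\ell$. Both variances are at most $\mu$. By (ii), $\mathbb E B\le2^{-g/2}\mu$.

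Suppose first that $\mu\ge2^{g/2}$. By the inequalities of Chebyshev and Markov, except with probability $\theta+136\theta^{-2}2^{-g/2}\le\frac34\cdot2^{-s-1}$, the vertex $v$ is not deferred and
\[
|Y-\mu|\le\theta\mu/8,\qquad Z\le(1-7\theta/8)\mu,\qquad B\le\theta\mu/8.
\]
Among the kept nodes, $v$ then has a list of size $\ell'\le2\mu$ and surplus at least $5\theta\mu/8\ge2^{-g}\ell'$.

Now suppose that $\mu<2^{g/2}$. Then $\kappa=0$ and $\mu=\ell$, and (ii) gives $\mathbb E B\le\ell^22^{-3g/2}\le2^{-g/2}$. Except with probability $\theta+2^{-g/2}\le\frac34\cdot2^{-s-1}$, the vertex keeps its whole list, so $\ell'=\ell$. Its surplus is then at least $1\ge2^{-g}\ell'$.

In both cases the surplus is positive, so each kept node of $v$ has fewer than $2\ell'\le4\mu\le2^{Wg}$ kept neighbors. The last step of the construction thus removes no node of $v$. Removing other nodes cannot decrease the surplus of $v$.
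\end{proof}

\subsection{The rotating schedule}

\begin{lem}\label{lem:repeat}
Suppose there is an $s$-colorer of cost $S$. For every $K\le3W$ there is a procedure of cost $K(S+O(k+Ws))$ on $k$-bounded instances that outputs a partial coloring with the following property. If $\sigma_X(v)\ge2^{-D}\ell_X(v)>0$, then $v$ is left uncolored with probability at most $2^{-s(K-R)}$, where
\[
R=\lfloor(K+D/g)/W\rfloor+1.
\]
\end{lem}

\begin{proof}
In round $j=1,\dots,K$, apply Lemma~\ref{lem:sparsify} to the current instance with $r=j$, and run the colorer on the result. Then pass to the residual of the current instance. Lemma~\ref{lem:book} gives the cost.

While $v$ is uncolored, its list size never increases, and it never falls below the initial surplus. So the level of $v$ decreases by at most $D/g+1$ in total. If $v$ is never colored, the integers $j-\lev(v)$ are therefore strictly increasing in $j$ and lie in an interval of length $K+D/g$. The vertex rests exactly when this integer is a multiple of $W$, which happens at most $R$ times.

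In a round where $v$ is uncolored and does not rest, it stays uncolored with conditional probability at most $2^{-s-1}+2^{-s-1}=2^{-s}$. Let $I_j$ indicate that $v$ is uncolored after round $j$, and let $n_j$ be the number of such rounds so far. Then $I_j2^{sn_j}$ is a supermartingale with initial value $1$. Since $I_K=1$ implies $n_K\ge K-R$, the bound follows.
\end{proof}

\subsection{Iterating the composition}

Let $s_i=3W^i$, and let $t$ be the largest index with $s_t\le\log N$, so $t\le W$. We construct an $s_i$-colorer of cost $C_is_i$ for each $i\le t$. Lemma~\ref{lem:trial} gives $C_0=O(W)$.

Given the $s_i$-colorer, apply Lemma~\ref{lem:repeat} with $s=s_i$, $K=W+4$, $k=20Ws_{i+1}$ and $D=20s_{i+1}$. Then $D/g=W$ and $R=3$. An $s_{i+1}$-secure vertex stays uncolored with probability at most $2^{-(W+1)s_i}\le2^{-s_{i+1}-1}$, so we have an $s_{i+1}$-colorer. Its cost satisfies
\[
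C_{i+1}\le(1+4/W)\big(C_i+O(W^2)\big).
\]
Because $t\le W$, we get $C_t=O(W^3)$.

Finally, take the instance consisting of all nodes. It is $\lceil\log N\rceil$-bounded, and every vertex has surplus at least $1$ and list size at most $N$. Let $q=\lceil\log N/s_t\rceil\le W$. Apply Lemma~\ref{lem:repeat} to the $s_t$-colorer with $K=2q+4$ and $D=\log N$. Since $D/g\le q$ and $W\ge6$, we have $R\le q+2$. Each vertex is thus left uncolored with probability at most $2^{-s_t(q+2)}<1/N$, so some seed colors every vertex. The cost is
\[
K\big(C_ts_t+O(\log N+Ws_t)\big)=O(\lambda^3\log N).
\]
The deterministic algorithm tries all seeds, checks whether every vertex is colored, and prints the first complete coloring it finds. \qed

\begin{thebibliography}{CLMMOS18}
\small
\bibitem[ABI86]{ABI86} N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms}, 1986.
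\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H\aa stad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Struct. Algorithms}, 1992.
\bibitem[Arm98]{Arm98} R. Armoni. On the derandomization of space-bounded computations. RANDOM 1998.
\bibitem[BEPS16]{BEPS16} L. Barenboim, M. Elkin, S. Pettie, J. Schneider. The locality of distributed symmetry breaking. \emph{J. ACM}, 2016.
\bibitem[CDP20]{CDP20} A. Czumaj, P. Davies, M. Parter. Simple, deterministic, constant-round coloring in the congested clique. PODC 2020.
\bibitem[CFGUZ19]{CFGUZ19} Y.-J. Chang, M. Fischer, M. Ghaffari, J. Uitto, Y. Zheng. The complexity of $(\Delta+1)$ coloring in congested clique, massively parallel computation, and centralized local computation. PODC 2019.
\bibitem[CLMMOS18]{CLMMOS18} A. Czumaj, J. \L\k{a}cki, A. M\k{a}dry, S. Mitrovi\'c, K. Onak, P. Sankowski. Round compression for parallel matching algorithms. STOC 2018.
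\bibitem[CSV84]{CSV84} A. Chandra, L. Stockmeyer, U. Vishkin. Constant depth reducibility. \emph{SIAM J. Comput.}, 1984.
\bibitem[Gha22]{Gha22} M. Ghaffari. Local computation of maximal independent set. FOCS 2022.
\bibitem[GU19]{GU19} M. Ghaffari, J. Uitto. Sparsifying distributed algorithms with ramifications in massively parallel computation and centralized local computation. SODA 2019.
\bibitem[HM85]{HM85} D. Hochbaum, W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM}, 1985.
\bibitem[HU16]{HU16} W. Hoza, C. Umans. Targeted pseudorandom generators, simulation advice generators, and derandomizing logspace. arXiv, 2016; STOC 2017.
\bibitem[II86]{II86} A. Israeli, A. Itai. A fast and simple randomized parallel algorithm for maximal matching. \emph{Inf. Process. Lett.}, 1986.
\bibitem[KW85]{KW85} R. Karp, A. Wigderson. A fast parallel algorithm for the maximal independent set problem. \emph{J. ACM}, 1985.
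\bibitem[Lub86]{Lub86} M. Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 1986.
\bibitem[MR02]{MR02} M. Molloy, B. Reed. \emph{Graph Colouring and the Probabilistic Method}. Springer, 2002.
\bibitem[NN93]{NN93} J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 1993.
\bibitem[Ope26]{Ope26} OpenAI. Exact derandomization of logarithmic space: L = RL = BPL. Preprint, September 2026.
\bibitem[PS89]{PS89} N. Pippenger, J. Spencer. Asymptotic behavior of the chromatic index for hypergraphs. \emph{J. Combin. Theory A}, 1989.
\bibitem[Rei08]{Rei08} O. Reingold. Undirected connectivity in log-space. \emph{J. ACM}, 2008.
\bibitem[R\"od85]{Rod85} V. R\"odl. On a packing and covering problem. \emph{European J. Combin.}, 1985.
\bibitem[RVW02]{RVW02} O. Reingold, S. Vadhan, A. Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. \emph{Ann. of Math.}, 2002.
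\bibitem[SZ99]{SZ99} M. Saks, S. Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. \emph{J. Comput. Syst. Sci.}, 1999.
\bibitem[Tri08]{Tri08} V. Trifonov. An $O(\log n\log\log n)$ space algorithm for undirected st-connectivity. \emph{SIAM J. Comput.}, 2008.
\bibitem[Yan26]{Yan26} J. Yang. Approximating random walks in $\widetilde O(\log n+\log^2\kappa)$ space for $\kappa$-conditioned graphs. arXiv:2610.06796, 2026.
\end{thebibliography}
\end{document}
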